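# Relaxation of Heisenberg spin glass films at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Experiments on CuMn multilayers indicate that a spin glass film, unlike the bulk, reaches magnetic equilibrium. We prove this for classical isotropic Heisenberg films with Langevin dynamics, at every temperature $T>0$ and thickness $\mathcal L$, for arbitrary bounded short-range couplings. In linear response, the zero-field-cooled magnetization approaches the field-cooled one exponentially. The relaxation time is at most $\exp[C\mathcal L^2(1+J/T)^2]$, whatever the lateral size. From any initial state, the remanent magnetization decays faster than every power of time. After a quench, the range of spin correlations stays bounded.

---

Spatial dimension $D$ controls how long a spin glass remembers its preparation. The lower critical dimension of the Ising model is estimated to be near 2.5 [1], so a film should eventually equilibrate at temperatures where the bulk is frozen. The crossover from $D=3$ to $D=2$ dynamics has been studied in experiments [2] and simulations [3].

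Li, Orbach and Kenning [4] recently followed 4.5 nm CuMn layers until the zero-field-cooled and field-cooled magnetizations, $M_{\rm ZFC}$ and $M_{\rm FC}$, met. This took about $10^5$ s at 23.75 K. From fits to an assumed power law, they inferred that correlations grow faster in $D=2$ than in $D=3$. Their evidence covers one thickness and temperatures within 1 K of freezing.

The closest rigorous results are static. Continuous symmetry excludes spin order in $D=2$ [5]. OpenAI [6] and Ding, Huang and Yang [7] have now proved exponential decay of equilibrium correlations in the square-lattice Heisenberg model, for nonnegative couplings. Frustration poses a further problem for dynamics. Rotation-invariant variables such as the chirality can order over longer distances than the spins [8], and their relaxation cannot be assumed to be fast.

This paper proves that the magnetization of a Heisenberg film relaxes whatever those variables do. The result concerns a microscopic model, and no measurements or simulations are reported.

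A *film* is a finite set of sites carrying unit vectors $S_x\in\mathbb R^3$. Each site has a lateral position in $\mathbb Z^2$, and at most $\mathcal L$ sites share a position. Let $|x-y|$ be the maximum-norm distance between positions, and $B_r(x)$ the set of sites within distance $r$ of $x$. The couplings vanish for $|x-y|>1$ and obey $\sum_y|J_{xy}|\le J$. Their signs and arrangement are arbitrary. Any finite interaction range is covered by grouping positions into cells.

Put $K_{xy}=J_{xy}/T$ and $b=\mathcal L(1+J/T)$. Absolute constants are written $C$, and subscripts show any other dependence. With $R_x=S_x\times\nabla_x$, the reduced energy and the Langevin generator are

$$U=-\sum_{x<y}K_{xy}S_x\cdot S_y,\qquad \mathcal G=\sum_x(R_x-h_x)\cdot R_x,\qquad h_x=R_xU. \tag{1}$$

Time is measured in units of the single-spin diffusion time. We write $P_t=e^{t\mathcal G}$, $\pi\propto e^{-U}$ for the Gibbs measure, and $R=\sum_xR_x$ for the generator of global rotations.

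For a weak field applied to, or removed from, an equilibrated sample, the ratio $\alpha=M_{\rm ZFC}/M_{\rm FC}$ used in [4] is given by

$$1-\alpha(t)=\frac{M_{\rm TRM}(t)}{M_{\rm FC}}=\frac{\pi(MP_tM)}{\pi(M^2)},\qquad M=\sum_xS_x^1, \tag{2}$$

where $M_{\rm TRM}$ is the thermoremanent magnetization.

**Theorem.** *Let $t_*=\exp(Cb^2)$. The following hold for every film and every $T>0$.*

*(i) For all smooth $F,G$ and each axis $c$,*

$$|\pi(F\,R^cG)|\le t_*\,\pi(|\nabla F||\nabla G|). \tag{3}$$

*Consequently,*

$$0\le1-\alpha(t)\le e^{-t/t_*}. \tag{4}$$

*(ii) For every $k$ and every initial configuration,*

$$|\mathbb E\,S_x(t)|\le C_{b,k}\,t^{-k}. \tag{5}$$

*(iii) After a quench from infinite temperature, for every $k$ and all $t\ge0$,*

$$|\mathbb E\,S_x(t)\cdot S_y(t)|\le C_{b,k}(1+|x-y|)^{-k}. \tag{6}$$

No disorder average is taken. Equation (5) bounds $M_{\rm TRM}$ per spin for any cooling field and any cooling history. Equation (6) bounds, for all times, the spatial moments from which the coherence length is defined.

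The proof first shows that a weakly dissipating region cannot sustain a spin direction. The mechanism, a fourth variation in noncommuting rotations summed over scales, is due to [6]. Lemma 2 below is a version that holds out of equilibrium, with the error controlled by entropy production in the spirit of [9]. We then build local rotations that nearly preserve $\pi$, analogous to the dressed charges of [10]. Their commutators give Eq. (3), which is a sector condition in the sense of [11].

We use three standard estimates [12,13]. They also hold when only the spins in a set $B$ move and the rest are frozen, with $\pi$ replaced by the conditional measure. Throughout, $\|\cdot\|$ is the supremum norm.

First, since $\operatorname{Hess}U\ge-Cb$, the reverse Poincaré inequality gives

$$\|\nabla_BP_sg\|\le C(b^{1/2}+s^{-1/2})\|g\|. \tag{7}$$

Second, let $\mu_s$ be the law at time $s$ from any initial configuration. Let $\mathcal H$ denote relative entropy, and let $I(\mu)=\mu(|\nabla_B\ln(d\mu/d\pi)|^2)$, which is convex in $\mu$. Then

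$$\mathcal H(\mu_1|\pi)\le Cb^2|B|,\qquad \frac{d}{ds}\mathcal H(\mu_s|\pi)=-I(\mu_s). \tag{8}$$

The bound follows from Girsanov's formula and the boundedness of the free heat kernel at time 1.

Third, Bochner's formula at each site and the maximum principle give a finite speed of propagation. With $\Lambda_{yz}=|K_{yz}|+b\delta_{yz}$,

$$\|\nabla_yP_sg\|\le\sum_z(e^{s\Lambda})_{yz}\|\nabla_zg\|,\qquad \sum_ye^{|y-z|}(e^{s\Lambda})_{yz}\le e^{4bs}. \tag{9}$$

For a vector field $V$ on configuration space, define $\operatorname{div}V$ by $\pi(VF)=-\pi(F\operatorname{div}V)$. Thus $\operatorname{div}R_x=-h_x$ and $\operatorname{div}\nabla u=\mathcal Gu$. A function or field *lives in* $B$ if it depends and acts only on spins in $B$.

A triple of functions $z^c$, or of fields $Z^c$, is *covariant* if it transforms as a vector under global rotations. Then, with summation over repeated spin indices,

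$$z^c=-\tfrac12\epsilon_{cad}R^az^d,\qquad Z^c=-\tfrac12\epsilon_{cad}[R^a,Z^d]. \tag{10}$$

For a function $f$ of lateral position, put $R_f=\sum_xf_xR_x$. Direct differentiation gives, for $x\ne y$,

$$\begin{aligned}
R_fU&=\sum_{x<y}K_{xy}(f_y-f_x)\,S_x\times S_y,\\
(R_x\times R_y)(S_x\cdot S_y)&=S_x\times S_y,\\
(R_x\times R_y)^c(S_x\times S_y)^a&=S_x^cS_y^a+S_x^aS_y^c .
\end{aligned}\tag{11}$$

We begin with a single region. Fix a center and a length $\ell\ge\max(b,8)$, and freeze the spins outside $B=B_{5\ell}$. Let $\nu$ be a smooth positive law on the spins in $B$ with $I(\nu)\le\ell^{-q}$. For fields acting only in $B$,

$$|\nu(\operatorname{div}V)|=|\nu(V\ln(d\nu/d\pi))|\le\|V\|\,\ell^{-q/2}. \tag{12}$$

Every field in the next two proofs has norm at most $\ell^C$. We take $q$ to be a large absolute constant, so that integration by parts under $\nu$ is valid up to $O(1/\ell)$. We denote this by $\approx$. For example, $\nu((R_f^aU)G)\approx\nu(R_f^aG)$.

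An *$r$-bump* is a function $f$ supported in a square of side $10r$ inside $B$, with $|f|\le1$ and $|f_x-f_y|\le|x-y|/r$. The bonds touching its support have total weight $\sum|K_{xy}|\le Cbr^2$. This is where two-dimensionality enters.

**Lemma 1.** *For $r$-bumps $f,g$ and any axes $a,d$, $\ \nu((R_f^aR_g^dU)^2)\le Cb^2$.*

*Proof.* Put $V=R_f^a$ and $W=R_g^d$. On a bond $xy$ we have $V=f_x\Sigma^a+(f_y-f_x)R_y^a$, where $\Sigma=R_x+R_y$, and similarly for $W$. The operator $\Sigma^a$ annihilates $S_x\cdot S_y$ and commutes with $R_y^a$. Each term of $V^2U$ therefore carries two differences, and $|V^2U|\le Cb$.

In $WV^2WU$, the only term with fewer than two differences is a multiple of $\Sigma^d(\Sigma^a)^2(S_x\times S_y)^d$. It vanishes, because $(\Sigma^a)^2$ multiplies this component by $0$ or $-1$ and $\Sigma^d$ annihilates it. Hence $|WV^2WU|\le Cb$.

Integration by parts gives $\nu((VU)^2)\approx\nu(V^2U)\le Cb$, and then
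$$\nu((VU)^4)\approx3\nu((VU)^2V^2U)\le Cb^2.$$
The same holds for $W$. For $\Phi=VWU$, two more integrations give
$$\nu((VU)(WU)\Phi)\approx\nu(\Phi^2)+\nu(WV^2WU).$$
By Hölder's inequality, $\nu(\Phi^2)\le Cb\,\nu(\Phi^2)^{1/2}+Cb$. ∎

**Lemma 2.** *If $z$ is a covariant triple of functions living in $B_\ell$, then $|\nu(z)|\le Cb(\ln\ell)^{-1/2}\|z\|$.*

*Proof.* Take $\phi=1$ on $B_{2\ell}$ and $\phi=0$ outside $B_{3\ell}$, with Lipschitz constant $1/\ell$. Set $X=R_\phi U$.

For dyadic $1\le r\le\ell/8$ and $k\in\mathbb Z^2$, let $\chi_k(x)=\prod_{i=1}^2(1-|x_i/r-k_i|)_+$. These functions sum to one. Let $\tilde\chi_k(x)=\min\{1,(3-|x-rk|/r)_+\}$, and define

$$A_{xy}=\tfrac12(\phi_y-\phi_x)\sum_k\big[\chi_k(x)\tilde\chi_k(y)+\tilde\chi_k(x)\chi_k(y)\big]. \tag{13}$$

This kernel is antisymmetric and equals $\phi_y-\phi_x$ on every bond. It vanishes if either site lies in $B_\ell$ or outside $B_{4\ell}$. Introduce

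$$O_r=\sum_{x<y}A_{xy}R_x\times R_y,\qquad Y_r=\sum_{x<y}A_{xy}h_x\times h_y,\qquad N_r=e^UO_re^{-U}. \tag{14}$$

Equation (11) gives $O_rU=-X$, so $N_r=X+Y_r$. Two integrations by parts give $\nu(N_r^cG)\approx\nu(O_r^cG)$.

Equation (11) also gives
$$O_r\cdot X=2\sum_{x<y}K_{xy}(\phi_y-\phi_x)^2S_x\cdot S_y=R_\phi\cdot X.$$
Hence

$$\nu(X\cdot Y_r)=\nu(X\cdot N_r)-\nu(|X|^2)\approx\nu(O_r\cdot X-R_\phi\cdot X)=0. \tag{15}$$

For $r\le r'$, it follows that $\nu(Y_r\cdot Y_{r'})\approx\nu(O_r\cdot Y_{r'})$. By Eq. (11), $O_r^ch_x^a$ is symmetric in $c$ and $a$. Terms in which both derivatives hit the same factor $h$ therefore cancel in the cross product. With $A'$ the kernel at scale $r'$, what remains is

$$O_r\cdot Y_{r'}=\tfrac12\sum_{x,y,x',y'}A_{xy}A'_{x'y'}\,\epsilon_{cad}\epsilon_{ca'd'}\,(R_x^ah_{x'}^{a'})(R_y^dh_{y'}^{d'}). \tag{16}$$

In the $k$th term of Eq. (13), write $\phi_y-\phi_x=(\phi_y-\phi_{rk})-(\phi_x-\phi_{rk})$. This expresses $A$ as a sum of $O(\ell^2/r^2)$ products $f_xg_y$ of $r$-bumps, each with coefficient $O(r/\ell)$. Decompose $A'$ in the same way. Equation (16) becomes a sum of products $(R_fR_{f'}U)(R_gR_{g'}U)$. Only boundedly many terms of $A'$ contribute for each term of $A$.

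The factor $R_fR_{f'}U$ involves only differences of $f'$ on bonds touching the support of $f$. We may therefore subtract $f'_{rk}$ from $f'$ and cut it off between distances $4r$ and $5r$ from $rk$. The result is $O(r/r')$ times an $r$-bump. Lemma 1 and the Cauchy–Schwarz inequality give

$$|\nu(O_r\cdot Y_{r'})|\le C\,\frac{\ell^2}{r^2}\,\frac r\ell\,\frac{r'}\ell\,\Big(\frac{br}{r'}\Big)^2=Cb^2\,\frac r{r'}. \tag{17}$$

The average $\bar Y$ of $Y_r$ over the dyadic scales thus obeys $\nu(|\bar Y|^2)\le Cb^2/\ln\ell$.

Finally, normalize $\|z\|=1$. Since $O_rz=0$, we have $\nu(N_r^az^d)\approx0$, and so
$$\nu(R^az^d)=\nu(R_\phi^az^d)\approx\nu(X^az^d)\approx-\nu(\bar Y^az^d).$$
The errors involve no derivative of $z$. Equation (10) completes the proof. ∎

The dynamics itself supplies such laws $\nu$, which turns Lemma 2 into a pointwise statement.

**Lemma 3.** *For $z$ as in Lemma 2, there is a covariant field $W$ such that $W$ and $z-\operatorname{div}W$ live in $B_{6\ell}$, and*

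$$\|W\|\le\ell^{q'}\|z\|,\qquad \|z-\operatorname{div}W\|\le Cb(\ln\ell)^{-1/2}\|z\|, \tag{18}$$

*where $q'$ is an absolute constant.*

*Proof.* Let $P_s^B$ be the dynamics with the spins outside $B$ frozen, and put $z'=\tau^{-1}\int_1^{1+\tau}P_s^Bz\,ds$. At each configuration $z'=\nu(z)$, where $\nu$ is the time-averaged law started there. Equation (8) and convexity give $I(\nu)\le Cb^2|B|/\tau$. This is at most $\ell^{-q}$ when $\tau$ is a suitable fixed power of $\ell$, so Lemma 2 bounds $\|z'\|$.

Set
$$W=-\frac1\tau\int_1^{1+\tau}ds\int_0^s\nabla_BP_u^Bz\,du.$$
Then $\operatorname{div}W=z-z'$, and Eq. (7) bounds $\|W\|$. Covariance holds because $P^B_s$ commutes with rotations of all spins, including the frozen ones. ∎

We now construct the local rotations. Choose $\ell_0=\exp(Cb^2)$ so that the contraction factor in Eq. (18) is at most $6^{-7-q'}$, and put $\ell_n=6^n\ell_0$. The letter $Q$ denotes constants of the form $\exp(Cb^2)$.

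Orient each bond. Apply Lemma 3 to its current $j_{xy}=K_{xy}S_x\times S_y$ at scale $\ell_0$, then to the remainder at scale $\ell_1$, and so on. Let $W^n_{xy}=-W^n_{yx}$ be the sum of the first $n$ fields obtained, and define
$$V_x^n=R_x-\sum_yW^n_{xy}.$$
This field is covariant and lives in $B_{\ell_n+1}(x)$. Since $\operatorname{div}R_x=\sum_yj_{xy}$,

$$\sum_xV_x^n=R,\qquad \|V_x^n\|\le Q,\qquad \|V_x^{n+1}-V_x^n\|+\|\operatorname{div}V_x^n\|\le Q\,6^{-7n}. \tag{19}$$

Equation (3) will follow by writing these fields as commutators. For real fields $V,Z$, put
$$\{V,Z\}=(\operatorname{div}Z)V-(\operatorname{div}V)Z.$$
Then $\operatorname{div}\{V,Z\}=\operatorname{div}[V,Z]$, and integration by parts gives

$$\pi\big(F([V,Z]-\{V,Z\})G\big)=\pi\big((ZF)(VG)-(VF)(ZG)\big). \tag{20}$$

Fix $x$. We construct covariant fields $Z_n$, living in $B_{5\ell_n}(x)$, with $\operatorname{div}Z_n=\operatorname{div}V_x^n$. The construction starts from $Z_{n_0}=V_x^{n_0}$, with $n_0$ chosen below. Given $Z_n$, put
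$$\tilde Z_n=Z_n+V_x^{n+1}-V_x^n,\qquad V=\sum_{y\in B_{3\ell_{n+1}}(x)}V_y^{n+1}.$$

The interior terms $W$ cancel in $V$. Thus $V$ is the rigid rotation of $B_{3\ell_{n+1}}(x)$ plus fields living outside $B_{2\ell_{n+1}-1}(x)$. The latter commute with $\tilde Z_n$, which lives in $B_{\ell_{n+1}+1}(x)$. By Eq. (10), $\tilde Z_n^c=-\frac12\epsilon_{cad}[V^a,\tilde Z_n^d]$. We define

$$Z_{n+1}^c=-\tfrac12\epsilon_{cad}\{V^a,\tilde Z_n^d\}. \tag{21}$$

This field is covariant, has the required support, and satisfies $\operatorname{div}Z_{n+1}=\operatorname{div}\tilde Z_n=\operatorname{div}V_x^{n+1}$.

Equation (19) gives $\|V\|\le Q6^{2n}$ and $\|\operatorname{div}V\|\le Q6^{-5n}$. Hence
$$\|Z_{n+1}\|\le Q_16^{-5n}(1+\|Z_n\|),\qquad Q_1=\exp(Cb^2).$$
Let $n_0$ be the first index with $Q_16^{-5n_0}\le1/2$, so that $6^{5n_0}\le Q$. By induction $\|Z_n\|\le Q$, and therefore $\|Z_n\|+\|\tilde Z_n\|\le Q6^{-5n}$ for all $n\ge n_0$.

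With $B'=B_{5\ell_{n+1}}(x)$, Eq. (20) now yields

$$|\pi(F(\tilde Z_n^c-Z_{n+1}^c)G)|\le Q\,6^{-3n}\,\pi(|\nabla_{B'}F||\nabla_{B'}G|). \tag{22}$$

Each site belongs to at most $Q6^{2n}$ of the sets $B'$. By the Cauchy–Schwarz inequality, the sum of Eq. (22) over $x$ is at most $Q6^{-n}\pi(|\nabla F||\nabla G|)$.

The construction telescopes:
$$V_x^n-Z_n=\sum_{n_0\le i<n}(\tilde Z_i-Z_{i+1}).$$
Sum this over $x$ and let $n\to\infty$. The left side tends to $R$, because the film is finite and $Z_n\to0$. This proves Eq. (3).

We turn to relaxation. Call $g$ *charged* if $R^3g=ig$. An example is $S_x^1+iS_x^2$, and $P_t$ preserves the property.

For charged $g$ and $p\ge2$, take $G=P_tg$ and $F=|G|^{p-2}\bar G$ in Eq. (3), which extends to $C^1$ functions by approximation. With $u=|\nabla|G||^2$ and $w=|\nabla G|^2-u$,
$$|\nabla F|^2=|G|^{2p-4}[(p-1)^2u+w],\qquad \operatorname{Re}\nabla F\cdot\nabla G=|G|^{p-2}[(p-1)u+w].$$
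Therefore $|\nabla F||\nabla G|\le\sqrt{p-1}\,\operatorname{Re}\nabla F\cdot\nabla G$, and Eq. (3) gives
$$\pi(|G|^p)\le t_*\sqrt{p-1}\;\pi(\operatorname{Re}\nabla F\cdot\nabla G)=-\frac{t_*\sqrt{p-1}}{p}\,\frac d{dt}\pi(|G|^p).$$
Integrating,

$$\|P_tg\|_{L^p(\pi)}\le\exp\Big(-\frac{t}{t_*\sqrt{p-1}}\Big)\|g\|_{L^p(\pi)}. \tag{23}$$

For $g=\sum_x(S_x^1+iS_x^2)$, isotropy gives $1-\alpha(t)=\|P_{t/2}g\|_2^2/\|g\|_2^2$. The case $p=2$ is then Eq. (4), and part (i) is proved.

Arbitrary initial states require one more estimate. For a film contained in $B_n$, with $n\ge1$, we claim that

$$\mathcal H(\mu_t|\pi)\le\eta_b(t)\,n^2,\qquad \eta_b(t)\to0\ \text{ as }t\to\infty, \tag{24}$$

uniformly in the couplings, in $n$ and in the initial configuration.

Let $\lambda$ be the uniform product measure. Equation (8) implies $\mathcal H(\mu_t|\lambda)\le C_bn^2$ for $t\ge1$. Fix an integer $m$, and let $\Gamma_i$ be the set of sites with a lateral coordinate congruent to $i$ modulo $m$. Each site lies in at most two of these sets. Shearer's inequality gives, for the marginals,
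$$\sum_i\mathcal H(\mu_t^{\Gamma_i}|\lambda)\le2\mathcal H(\mu_t|\lambda).$$
The marginal of $\pi$ on $\Gamma_i$ has density at least $e^{-2b|\Gamma_i|}$. Hence $\mathcal H(\mu_t^{\Gamma_i}|\pi^{\Gamma_i})\le C_bn^2/m$ for some $i$.

Given the spins in $\Gamma_i$, the measure $\pi$ factorizes over cells of at most $\mathcal Lm^2$ sites. By bounded perturbation and tensorization [12], this conditional measure satisfies a logarithmic Sobolev inequality with a constant $C_{b,m}$. The chain rule for entropy gives
$$\mathcal H(\mu_t|\pi)\le C_bn^2/m+C_{b,m}I(\mu_t).$$
With Eq. (8), this implies $\mathcal H(\mu_t|\pi)\le C_bn^2\,(1/m+e^{-(t-1)/C_{b,m}})$. Since $m$ is arbitrary, Eq. (24) follows.

Now let $g$ be charged with $\|g\|=1$, and let $0<\varepsilon<1$. For large $u$, choose $\sqrt p=u/[t_*\ln(e/\varepsilon)]$. Equation (23) and Markov's inequality give $\pi(|P_ug|>\varepsilon)\le e^{-p}$. The entropy inequality $\mu(E)\le[\mathcal H(\mu|\pi)+\ln2]/\ln[1/\pi(E)]$ then yields, at every configuration,

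$$|P_{2u}g|=|\mu_u(P_ug)|\le\varepsilon+\frac{\eta_b(u)n^2+\ln2}{p}. \tag{25}$$

If $n\le36bu$, the last term tends to zero as $u\to\infty$, because $p$ grows as $u^2$.

Put $\|g\|_*=\|g\|+\|\nabla g\|$, and apply Eq. (7) for one further unit of time. We conclude that for any $\delta>0$, all $s\ge s_0(b,\delta)$, and every film contained in $B_{12bs}$,

$$\|P_sg\|_*\le\delta\,\|g\|_*\qquad\text{for charged }g. \tag{26}$$

It remains to remove the restriction on size. Let $g$ live in $B_r$, and let $P'_s$ be the dynamics of the subfilm $B_{r+6bs}$ with its outgoing bonds deleted. Duhamel's formula and Eq. (9) give

$$\|P_sg-P'_sg\|\le C_b(r+1)^2e^{-s}\|g\|_*. \tag{27}$$

For large $t$, start from $g_0=S_x^1+iS_x^2$ and $r_0=0$. Define
$$s_i=2^i\sqrt t,\qquad r_{i+1}=r_i+6bs_i\le12bs_i,\qquad g_{i+1}=P'_{s_i}g_i,$$
using the subfilm $B_{r_{i+1}}(x)$ at stage $i$. The first $\lfloor\frac12\log_2t\rfloor$ stages last at most $t$ in total, and Eq. (26) applies to each. Since $P_t$ contracts the supremum norm,
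$$\|P_tg_0\|\le C\delta^{\lfloor\frac12\log_2t\rfloor}+C_bt^3e^{-\sqrt t}.$$
Taking $\delta=4^{-k}$ and using isotropy proves part (ii).

For part (iii), put $f=S_x^a$, $g=S_y^a$ and $\sigma=|x-y|/16b$. For $s\le\sigma$, Eq. (9) gives

$$\sum_z\|\nabla_zP_sf\|\,\|\nabla_zP_sg\|\le(e^{2s\Lambda})_{xy}\le e^{8bs-|x-y|}. \tag{28}$$

The identity
$$P_s(fg)-P_sf\,P_sg=2\int_0^sP_{s-u}(\nabla P_uf\cdot\nabla P_ug)\,du$$
then bounds its left side by $Ce^{-|x-y|/2}$.

If $t\ge\sigma$, condition on the configuration at time $t-\sigma$ and apply Eq. (5) to $P_\sigma f$ and $P_\sigma g$. If $t<\sigma$, both $P_tf$ and $P_tg$ have mean zero under the initial measure $\lambda$. Revealing the independent initial spins one at a time bounds their covariance by $C$ times the left side of Eq. (28). This completes the proof of the theorem. ∎

The finite thickness is essential. Consider the periodic $n\times n\times\mathcal L$ ferromagnet with bonds $J/6$, even $n\ge\mathcal L\ge4$, even $\mathcal L$, and $N=n^2\mathcal L$ spins. Folding the lateral directions makes it a film with at most $4\mathcal L$ sites per position. Summing the infrared bound [14] over nonzero wave vectors gives

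$$\frac{3\,\pi(M^2)}{N^2}\ge1-\frac{CT}{J}\Big(1+\frac{\ln n}{\mathcal L}\Big). \tag{29}$$

Also $\pi(|\nabla M|^2)\le N$. Whenever the right side of Eq. (29) exceeds $1/2$, Jensen's inequality in the spectral representation of Eq. (2) gives $1-\alpha(t)\ge e^{-6t/N}$.

At low temperature this holds up to $n\sim\exp(c\mathcal LJ/T)$, for an absolute $c>0$. The worst-case relaxation time of a film therefore lies between $\exp(c\mathcal LJ/T)$ and $\exp[C(\mathcal LJ/T)^2]$. For $n=\mathcal L\to\infty$, the remanence does not decay at any fixed time. Thus Eq. (4) has no analogue for general couplings in $D=3$. Table I collects the results.

**Table I.** Bounds proved here for isotropic Heisenberg spins.

| System | Preparation | Result |
|---|---|---|
| Any film, any $T>0$ | Equilibrium, weak field | $1-\alpha(t)\le e^{-t/t_*}$ |
| Any film, any $T>0$ | Arbitrary | $M_{\rm TRM}$ per spin is $O(t^{-k})$ for all $k$ |
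| Any film, any $T>0$ | Quench from $T=\infty$ | Correlation moments bounded in time |
| Bulk ferromagnet, low $T$ | Equilibrium, weak field | $1-\alpha(t)=1$ for all $t$ |

These results have definite limits. The model omits the weak anisotropy and the long-range exchange tail of CuMn, and the proof does not apply to Ising spins. It does not show that the chirality equilibrates. The time $t_*$ is an upper bound rather than an estimate for the samples of [4], and the growth exponent fitted there at intermediate times is not determined. The bulk comparison is proved only for an unfrustrated example.

In summary, the magnetic equilibration observed in [4] near the freezing temperature of one film holds for every isotropic Heisenberg film of the model at every positive temperature. The approach is exponential in linear response and faster than any power from any initial state. Any power-law decay of the remanence in such a film is therefore transient, as is the growth of its spin correlation length.

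---

[1] S. Boettcher, Phys. Rev. Lett. **95**, 197205 (2005).

[2] Q. Zhai *et al.*, Phys. Rev. B **95**, 054304 (2017).

[3] L. A. Fernandez *et al.*, Phys. Rev. B **100**, 184412 (2019); J. Phys. A **52**, 224002 (2019).

[4] H. Li, R. L. Orbach, and G. G. Kenning, arXiv:2604.13480.

[5] N. D. Mermin and H. Wagner, Phys. Rev. Lett. **17**, 1133 (1966); O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977).

[6] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026), github.com/openai/math.

[7] J. Ding, F. Huang, and P. Yang, arXiv:2611.04908.

[8] H. Kawamura and H. Yonehara, arXiv:cond-mat/0308102.

[9] R. Holley and D. Stroock, Commun. Math. Phys. **55**, 37 (1977).

[10] S. Bachmann, A. Bols, W. De Roeck, and M. Fraas, Commun. Math. Phys. **375**, 1249 (2020).

[11] T. Komorowski, C. Landim, and S. Olla, *Fluctuations in Markov Processes* (Springer, 2012).

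[12] D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014), Chaps. 4 and 5.

[13] A. Guionnet and B. Zegarliński, *Lectures on logarithmic Sobolev inequalities*, Séminaire de Probabilités XXXVI (Springer, 2003).

[14] J. Fröhlich, B. Simon, and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).
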